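\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theo}{Theorem}[section]
\newtheorem{Prop}[Theo]{Proposition}
\newtheorem{Lem}[Theo]{Lemma}
\newtheorem{Cor}[Theo]{Corollary}
\newtheorem{Conj}[Theo]{Conjecture}
\newtheorem{Hyp}[Theo]{Assumption}
\newtheorem{Def}[Theo]{Definition}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\Oc}{\mathcal O}\newcommand{\Ac}{\mathcal A}\newcommand{\Tc}{\mathcal T}
\newcommand{\Pc}{\mathcal P}\newcommand{\Rc}{\mathcal R}\newcommand{\Cc}{\mathcal C}
\newcommand{\Xc}{\mathcal X}\newcommand{\m}{\mathfrak m}\newcommand{\p}{\mathfrak p}
\newcommand{\MH}{\mathfrak M_H}\newcommand{\rb}{\bar\rho}\newcommand{\z}{\mathbf z}
\newcommand{\Iw}{\mathrm{Iw}}\newcommand{\RG}{\mathrm R\Gamma}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\Sel}{Sel}
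\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rank}{rank}\DeclareMathOperator{\Gal}{Gal}
\numberwithin{equation}{section}
\title{The non-commutative Iwasawa Main Conjecture\\ for towers of modular curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $p\geq5$ be a prime. For a large class of residual representations $\rb$, we prove a Main Conjecture with coefficients in the Iwasawa algebra of $\GL_2(\Z_p)$ for the $\rb$-part of the Jacobians of the curves $X(Np^n)$. We also prove its analogue for every $p$-adic Lie tower of Shimura curves over $\Q$. For the full modular tower, the result describes the classical Selmer group in terms of Kato's zeta elements. At finite level, it gives cases of the Equivariant Tamagawa Number Conjecture with coefficients in a non-commutative group ring. The proof transports the universal Main Conjecture of Fouquet and Wan to the tower, and shows that at infinite level every local cohomology class at $p$ comes from a point.
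\end{abstract}

\tableofcontents

\section{Introduction}

Let $E/\Q$ be an elliptic curve without complex multiplication, let $N$ be a multiple of its conductor and let $p\nmid N$ be a prime. Let $J_n$ be the Jacobian of the modular curve $X(Np^n)$, seen as a curve over $\Q$. The group $G=\GL_2(\Z_p)$ acts on the $J_n$. Let $H\subset G$ be the subgroup of matrices whose determinant is a root of unity. Put
\[
\Ac=\varinjlim_n J_n[p^\infty]_E,\qquad \Sel=\varinjlim_n\Sel^N_{p^\infty}(J_n/\Q)_E .
\]
The subscript $E$ denotes localization at the maximal ideal of the Hecke algebra attached to $E[p]$. The superscript $N$ means that no condition is imposed at the primes dividing $N$. Let $\Ac^-$ be the part of $\Ac$ on which complex conjugation acts by $-1$.

\begin{Theo}\label{TheoE}
There is a constant $p_E$, depending only on $E$, with the following property. Assume that $p>p_E$, that $E$ is ordinary at $p$ and that $a_p(E)\neq\pm1$. Then Kato's zeta elements define a $G$-equivariant morphism
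\[
Z:\Ac^-\longrightarrow\Sel .
\]
The Pontrjagin duals of its kernel and cokernel are finitely generated over $\Z_p[[H]]$, and
\[
[(\ker Z)^\vee]=[(\coker Z)^\vee]
\]
in the Grothendieck group of the category $\MH(G)$ of \cite{CFKSV}.
\end{Theo}

The kernel of $Z$ measures the divisibility of zeta elements, and so carries the $L$-values. The cokernel is the part of the Selmer group which zeta elements do not account for. The condition on $a_p(E)$ comes from the construction of the universal zeta element. Ordinarity serves only to quote the cyclotomic Main Conjecture for $E$ itself. No condition at $p$ is put on the other newforms in the tower.

\subsection{The Iwasawa Main Conjecture with non-commutative coefficients}

\subsubsection{Historical introduction}

\paragraph{Commutative families.}
K.~Kato \cite{Kato} attached a zeta element to each newform and conjectured that it is a basis of a fundamental line over the cyclotomic Iwasawa algebra. K.~Nakamura \cite{Nak} and P.~Colmez and S.~Wang \cite{CW} interpolated these elements over the universal deformation ring $R$ of a residual representation $\rb$. O.~Fouquet and X.~Wan \cite{FW} used this to prove Kato's conjecture for forms with arbitrary reduction at $p$. They stated a universal Main Conjecture over $R$ and proved it over a power-series subring. Fouquet \cite{Fou} then obtained it over $R$ under conditions on the tame level.

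The cyclotomic $\mu$-invariant of an irreducible $\rb$ is expected to vanish. H.~Geng and S.~Zhai \cite{GZ} proved this for a fixed elliptic curve at all large primes. W.~He and X.~Yan \cite{HY} proved the analytic statement for weight two newforms of trivial character at $p=2,3$.

\paragraph{Non-commutative families.}
D.~Burns and M.~Flach \cite{BF} and T.~Fukaya and Kato \cite{FK} extended the conjectures on special values to non-commutative coefficients. The formulation through $\MH(G)$ is that of \cite{CFKSV}. For Tate motives over totally real fields, the conjecture is a theorem of Ritter--Weiss \cite{RW} and Kakde \cite{Kak} when the $\mu$-invariant vanishes. In these last three works the group is the Galois group of a tower of number fields. Here it is the Galois group of a tower of curves. In theorem \ref{TheoE} it is that of the division tower of the universal elliptic curve.

\subsubsection{The main theorems}

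Let $\Sigma$ be a finite set of primes containing $p$ and let $\rb:G_\Sigma\to\GL_2(\F)$ be odd.

\begin{Hyp}\label{HypMain}\leavevmode
\begin{enumerate}
\item The image of $\rb$ contains a conjugate of $\SL_2(\F_p)$.
\item The semisimplification of $\rb|G_{\Q_p}$ is not a twist of $1\oplus1$ or of $1\oplus\bar\chi_{\mathrm{cyc}}$.
\item Kato's Main Conjecture holds at one classical point of $R$.
\end{enumerate}
\end{Hyp}

The third condition holds for instance under the hypotheses of \cite[Theorem 1.7]{FW} or of \cite[Theorem 1.1.2(b)]{BCS}. We also consider the following form of Conjecture A of \cite{CS}:
\begin{equation}\tag{$\mu$}\label{mu}
H^2(G_\Sigma,\rb_{\Iw})\text{ is finite.}
\end{equation}

Take a tower of Shimura curves over $\Q$ of level supported in $\Sigma$, with $p$-adic Lie group $H$ (definition \ref{DefTower}). Extend scalars to the cyclotomic $\Z_p$-extension, whose Galois group is $\Gamma$. Put $G=H\times\Gamma$ and $\Lambda=\Oc[[G]]$. Let $\Tc$ be the inverse limit of the $\rb$-parts of the Tate modules of the Jacobians, and let $\Ac$ be the direct limit of the $\rb$-parts of their $p$-divisible groups.

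Let $\Cc$ be either the category of finitely generated torsion $\Lambda$-modules, or the category $\MH$ of $\Lambda$-modules which are finitely generated over $\Oc[[H]]$. The latter is contained in the category $\MH(G)$ of \cite{CFKSV}. Write $K_0(\Lambda,\Cc)$ for the Grothendieck group of perfect complexes with cohomology in $\Cc$.

\begin{Theo}\label{TheoMain}
Make assumption \ref{HypMain}, and suppose that one of the following holds.
\begin{enumerate}
\item[(a)] Every $\ell\neq p$ in $\Sigma$ is ramified in $\rb$, and $\Cc$ is the category of torsion modules.
\item[(b)] Condition \eqref{mu} holds, and $\Cc=\MH$.
\end{enumerate}
Then:
\begin{enumerate}
\item There is a unique $\Lambda$-linear morphism $\z:\Tc^-\to H^1(G_\Sigma,\Tc)$ which induces Kato's $\Sigma$-partial zeta morphism on each newform of the tower. It is injective.
\item The cone of $\z:\Tc^-[-1]\to\RG(G_\Sigma,\Tc)$ is perfect, has cohomology in $\Cc$, and has class $0$ in $K_0(\Lambda,\Cc)$. In particular
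\[
[H^2(G_\Sigma,\Tc)]=[H^1(G_\Sigma,\Tc)/\z(\Tc^-)]\quad\text{in }K_0(\Cc).
\]
\item The group $H^2(G_\Sigma,\Ac)$ vanishes. The duals of the kernel and cokernel of the zeta morphism $Z:\Ac^-\to H^1(G_\Sigma,\Ac)$ lie in $\Cc$ and have the same class in $K_0(\Cc)$.
\end{enumerate}
\end{Theo}

The group $H$ may be finite and may have $p$-torsion. The curves may be compact, and their quaternion algebra may be ramified at $p$. For a single Galois cover of curves, we obtain the following.

\begin{Cor}\label{CorETNC}
Keep the hypotheses of theorem \ref{TheoMain}. Let $X_U$ be a curve of the tower, with finite group $\Delta$, and let $T_U$ be the $\rb$-part of the Tate module of its Jacobian. Let $\chi:\Gamma\to\Oc^\times$ have finite order and put $M=T_U\otimes\chi$. Assume that $L(V^*(1),0)\neq0$ for each irreducible constituent $V$ of $M\otimes_\Oc\bar L$. Then the cone of
\[
\z:M^-[-1]\longrightarrow\RG(G_\Sigma,M)
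\]
is a perfect complex of $\Oc[\Delta]$-modules with finite cohomology. Its class in the relative group $K_0(\Oc[\Delta],L)$ is zero.
\end{Cor}

This is the Equivariant Tamagawa Number Conjecture for $M$ with coefficients in $\Oc[\Delta]$, in its formulation by zeta morphisms. The conjectures for the individual newforms show only that the class is torsion.

\paragraph{What is not proved.}
We do not prove \eqref{mu} in any new case. We say nothing on the conjecture of \cite{CFKSV} for the division tower of an elliptic curve over $\Q$. The deep arithmetic input is that of the theorems quoted above, and the passage to non-commutative coefficients is short. The new statements are theorems \ref{TheoE} and \ref{TheoMain}, corollary \ref{CorETNC} and proposition \ref{PropKummer}.

\subsection{Outline of the proof}

By an argument of H.~Carayol \cite{Car}, $\Tc$ is the tensor product of the universal deformation $T$ with a bimodule $\Pc$ which is projective over $\Lambda$. The Galois cohomology of $T$ is given by an $m\times(m+1)$ matrix over $R$. The universal Main Conjecture says that the zeta element is, up to a unit, the vector of maximal minors of this matrix. Under \eqref{mu}, we deduce it for every $\Sigma$ by Weierstrass division. This is the usual method of propagation by congruences \cite{EPW,Nak}.

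We then apply $\Pc$. That zeta elements should be transported by bimodules is one of the axioms of \cite{FK}. To get an equality in $K_0(\Lambda,\Cc)$, we choose a minor which acts injectively on $\Pc$ with cokernel in $\Cc$, and we perform Gaussian elimination with pivots of the same kind. Finally, potentially ordinary forms have density zero in the full modular tower. This lets us identify $H^1(G_\Sigma,\Ac)$ with the Selmer group.

\subsubsection*{Notations}

Throughout, $p\geq5$ and $L/\Q_p$ is a finite extension with integers $\Oc$, uniformizer $\varpi$ and residue field $\F$. We write $G_\Sigma$ for the Galois group of the maximal extension of $\Q$ unramified outside $\Sigma\cup\{\infty\}$, and $H^i(M)$ for $H^i(G_\Sigma,M)$.

We fix a complex conjugation and a basis of $\Z_p(1)$. Thus $M^-$ is identified with the module $M(-1)^+$ of \cite{FW}. Let $\Q_n$ be the layer of degree $p^n$ of the cyclotomic $\Z_p$-extension $\Q_\infty$, and let $\Gamma_n=\Gal(\Q_n/\Q)$. Put $M_\Iw=M\hat\otimes_\Oc\Oc[[\Gamma]]$, with the Galois action for which $H^i(M_\Iw)$ is the Iwasawa cohomology of $M$.

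The dual of a discrete module $D$ is $D^\vee=\Hom_\Oc(D,L/\Oc)$. Duals of left modules are right modules, and our arguments apply equally to both. A $\Lambda$-module is torsion if it has rank zero over the Iwasawa algebra of a uniform open subgroup of $G$. The first two conditions of assumption \ref{HypMain} are in force from now on.

\section{Generalities on towers of Shimura curves}

\subsection{The universal deformation ring}

Let $(R,\m)$ be the universal deformation $\Oc$-algebra of $\rb$ as a representation of $G_\Sigma$, and let $T\simeq R^2$ be the universal deformation. A \emph{classical point} is a morphism $x:R\to\Oc_x$ to the integers of a finite extension of $L$ such that $V_x=T_x[1/p]$ is a Tate twist of the representation of a newform of weight at least $2$. Here $T_x=T\otimes_{R,x}\Oc_x$.

\begin{Prop}[{\cite[\S2.2]{FW}}]\label{PropDense}
The ring $R$ is reduced and its classical points are Zariski-dense.
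\end{Prop}

Put $\Rc=R[[\Gamma]]\simeq R[[X]]$ and $\Lambda_x=\Oc_x[[\Gamma]]$. The deformation $T_\Iw$ is classified by a morphism $\iota:R\to\Rc$, whose composition with the augmentation is the identity of $R$. A classical point extends to a morphism $\Rc\to\Lambda_x$, which we write $s\mapsto s(x)$.

\subsection{Tate modules in towers}

Let $B$ be an indefinite quaternion algebra over $\Q$ which is split outside $\Sigma$. We allow $B=M_2(\Q)$. For a compact open subgroup $U\subset B^\times(\mathbb A_f)$, let $Y_U/\Q$ be the Shimura curve, $X_U$ its smooth compactification and $J_U$ the Jacobian of $X_U$.

\begin{Def}\label{DefTower}
A \emph{tower} is a compact open subgroup $U_0$ together with a closed normal subgroup $U_\infty$ containing $\prod_{\ell\notin\Sigma}\GL_2(\Z_\ell)$, such that $H=U_0/U_\infty$ is a $p$-adic Lie group. Its \emph{levels} are the open normal subgroups of $U_0$ containing $U_\infty$.
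\end{Def}

For a level $U$, let $T_U$ be the direct summand of $T_pJ_U\otimes\Oc$ cut out by the maximal ideal attached to $\rb$ in the algebra of Hecke operators outside $\Sigma$. The corresponding summand for the Weil restriction from $\Q_n$ is $T_{U,n}=T_U\otimes_\Oc\Oc[\Gamma_n]$. We put
\[
\Tc=\varprojlim_{U,n}T_{U,n},\qquad \Ac=\varinjlim_{U,n}T_{U,n}\otimes_\Oc L/\Oc .
\]
The transition maps are push-forwards in the first limit and pull-backs in the second.

\begin{Prop}\label{PropTower}\leavevmode
\begin{enumerate}
\item There are $R[U_0/U]$-modules $P_U$, finite and free over $\Oc$, and isomorphisms $T_U\simeq P_U\otimes_RT$ compatible with push-forward and pull-back. The $R$-module $P_U\otimes_\Oc\bar L$ is a direct sum of classical points.
\item The $\Oc[U_0/U]$-module $P_U$ is projective. The $\Oc[[H]]$-modules
\[
P=\varprojlim_UP_U,\qquad P^*=\varprojlim_U\Hom_\Oc(P_U,\Oc)
\]
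are finitely generated and projective.
\end{enumerate}
\end{Prop}

\begin{proof}
Both parts are standard, and we recall the arguments.

By the theorems of Eichler--Shimura and Jacquet--Langlands, $T_U\otimes\bar L$ is a direct sum of representations $V_x\otimes\bar L$ with $x$ classical. Let $R$ act on each summand through $x$. The traces of Frobenius elements generate $R$ topologically \cite{Car}, and they act as Hecke operators. Hence $R$ preserves $T_U$.

The map $R[G_\Sigma]\to\mathrm{End}_R(T)$ is surjective by Burnside's theorem and Nakayama's lemma. Its kernel kills each $V_x$, hence kills $T_U$. So $T_U$ is a module over $\mathrm{End}_R(T)\simeq M_2(R)$. Morita equivalence gives the first part, with $P_U=\Hom_{R[G_\Sigma]}(T,T_U)$. As $T^-$ is free of rank one, $P_U\simeq T_U^-$ is a direct summand of $T_U$.

Let $Q=U'/U$ be a $p$-subgroup of $U_0/U$. An element of $U_0/U$ which fixes a point of $Y_U(\mathbb C)$ is represented by a conjugate of an element of finite order in $B^\times$. Its order therefore divides $12$. So $Q$ acts freely, and there is a Hecke-equivariant spectral sequence
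\[
H_i(Q,H_j(Y_U(\mathbb C),k))\Longrightarrow H_{i+j}(Y_{U'}(\mathbb C),k)\qquad(k=\F,\ \Oc).
\]
The homology in degrees $0$ and $2$ and the contribution of the cusps are Eisenstein. After localization at $\rb$ we get $H_1(Q,T_U/\varpi)=0$ and $(T_U)_Q=T_{U'}$.

Thus $T_U$ is free over $\Oc[Q]$. Taking for $Q$ a Sylow subgroup shows that $T_U$ is projective over $\Oc[U_0/U]$, and so is its $\Oc$-dual. Push-forward followed by pull-back is the norm of $Q$, so pull-back identifies $T_{U'}$ with $T_U^Q$. Since $H$ has an open pro-$p$ subgroup, both inverse systems consist, at small enough levels, of projective modules which are the coinvariants of one another. Their limits are therefore finitely generated and projective.
\end{proof}

It follows that
\begin{equation}\label{EqTypic}
\Tc\simeq P[[\Gamma]]\otimes_{R,\iota}T,\qquad \Ac\simeq D\otimes_{R,\iota}T,
\end{equation}
where $D$ is a discrete $\Rc$-module with $D^\vee\simeq P^*[[\Gamma]]$. The modules $P[[\Gamma]]$ and $P^*[[\Gamma]]$ are finitely generated and projective over $\Lambda$, and $\Rc$ acts on them $\Lambda$-linearly.

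\section{Fundamental lines and zeta elements}

\subsection{The universal zeta element as a vector of minors}

\begin{Lem}\label{LemMatrix}
Let $m=\dim_\F H^2(\rb)$. There is a matrix $A\in M_{m\times(m+1)}(R)$ with the following property. Let $W$ be a finite $R$-module, or a countable direct or inverse limit of finite $R$-modules. Then there is a quasi-isomorphism, natural in $W$, from
\[
[\,W^{m+1}\xrightarrow{\ A\ }W^m\,]\qquad\text{(degrees $1$ and $2$)}
\]
to the complex of continuous cochains of $W\otimes_RT$.
\end{Lem}

\begin{proof}
The complex $\RG(G_\Sigma,T)$ is perfect and commutes with derived base change \cite[Proposition 1.6.5]{FK}. The cohomology of $\rb$ lies in degrees $1$ and $2$, and Tate's Euler characteristic formula gives $\dim H^1(\rb)=m+1$. So there is a quasi-isomorphism from a complex $K=[R^{m+1}\xrightarrow{A}R^m]$ to the cochains of $T$.

It induces a natural map from $W\otimes_RK$ to the cochains of $W\otimes_RT$. This map is a quasi-isomorphism for $W=\F$. Both sides are exact in $W$, so it is one for all $W$ of finite cardinality. We conclude by taking limits. For inverse limits, we use that all cohomology groups at finite level are finite.
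\end{proof}

Let $\delta=(\delta_0,\dots,\delta_m)\in R^{m+1}$, where $(-1)^i\delta_i$ is the minor of $A$ obtained by deleting the $i$-th column. Then $A\delta=0$.

For a classical point $x$, Kato's $\Sigma$-partial zeta morphism is a map
\[
\z_x:T_{x,\Iw}^-\longrightarrow H^1(T_{x,\Iw}).
\]
It is characterized by the explicit reciprocity law. At a critical twist $V$, its composition with the dual exponential and the period map is multiplication by $L_\Sigma(V^*(1),0)$ (\cite[Theorem 12.5]{Kato}, \cite[\S3.1]{FW}).

\begin{Theo}[{\cite[Theorem 1.1]{Nak}, in the form of \cite[\S3.2.1]{FW}}]\label{TheoNak}
There is an $R$-linear map $\z_\Sigma:T^-\to H^1(T)$ whose base change to $T_{x,\Iw}$ is $\z_x$ for every classical point $x$.
\end{Theo}

Fix a basis of $T^-$. Then $\z_\Sigma$ is a vector $z\in R^{m+1}$ with $Az=0$. For $W$ as in lemma \ref{LemMatrix}, it defines the \emph{zeta morphism} $(W\otimes_RT)^-\to H^1(W\otimes_RT)$. The cone of this morphism is
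\begin{equation}\label{EqCone}
C(W)=[\,W\xrightarrow{\ z\ }W^{m+1}\xrightarrow{\ A\ }W^m\,]\qquad\text{(degrees $0,1,2$)}.
\end{equation}
We keep the letters $A,\delta,z$ for their images under $\iota$.

Consider a base change to a field over which $A$ has rank $m$. By Cramer's rule, the canonical isomorphism from $\mathrm{Det}^{-1}\RG$ to $H^1$ sends the evident basis to $\pm\delta$. The universal Main Conjecture of \cite[\S3.4]{FW} therefore takes the following form.

\begin{Conj}\label{ConjUniv}
There is a unit $\theta\in R^\times$ such that $z=\theta\delta$.
\end{Conj}

Likewise, Kato's Main Conjecture at $x$ says that $z(x)\in\Lambda_x^\times\cdot\delta(x)$. Removing the Euler factors at $\ell\in\Sigma\smallsetminus\{p\}$ does not affect this conjecture or either of its divisibilities. Indeed, it multiplies the zeta element and the characteristic ideal of $H^2$ by the same factor.

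\begin{Theo}[{\cite[Theorems 12.4 and 12.5]{Kato}}]\label{TheoKato}
For every classical point $x$, we have $\delta(x)\neq0$ and $z(x)\in\Lambda_x[1/p]\cdot\delta(x)$.
\end{Theo}

The first assertion says that $H^2(T_{x,\Iw})$ is torsion. The second is Kato's divisibility. His statement contains an additional local term, which is non-zero only for weight two forms without potentially good reduction at $p$. The second condition of assumption \ref{HypMain} excludes these.

\subsection{The universal Main Conjecture}

\begin{Prop}\label{PropUniv}
Under the hypotheses of theorem \ref{TheoMain}, conjecture \ref{ConjUniv} is true.
\end{Prop}

\begin{proof}
Suppose first that $\rb$ is ramified at each $\ell\neq p$ in $\Sigma$. Under the first two conditions of assumption \ref{HypMain}, \cite[Theorem 1.7]{Fou} then states that the Main Conjecture at one classical point implies the Main Conjecture for $T$. This settles case (a).

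Now assume \eqref{mu}. By lemma \ref{LemMatrix}, the cokernel of $A$ on $\Rc/\m\Rc=\F[[X]]$ is finite. So some minor lies outside $\m\Rc$, and we may assume it is $\delta_0$. Let $d$ be its Weierstrass degree. Weierstrass division gives
\[
z_0=\theta\delta_0+r,\qquad\theta\in\Rc,\quad r\in R[X],\quad\deg r<d .
\]
Let $x$ be classical. By theorem \ref{TheoKato}, $p^kr(x)$ is divisible by $\delta_0(x)$ in $\Lambda_x$ for some $k$. As $\delta_0(x)$ has Weierstrass degree $d$, uniqueness of the division gives $r(x)=0$. Hence $r=0$ by proposition \ref{PropDense}.

The vector $z-\theta\delta$ is killed by $A$ and its coordinate of index $0$ vanishes. Its other coordinates are thus killed by a square matrix of determinant $\delta_0$, which is not a zero-divisor in $\Rc$. So $z=\theta\delta$. At a point $x$ where Kato's conjecture holds, $\theta(x)$ is a unit. Since $\Rc\to\Lambda_x$ is a local morphism, $\theta$ is a unit. Applying the augmentation $\Rc\to R$ ends the proof.
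\end{proof}

\subsection{Determinants acting on a bimodule}

In this subsection, $\Lambda$ is a noetherian $\Oc$-algebra and $\Cc$ is a Serre subcategory of the finitely generated $\Lambda$-modules. Let $\Pc$ be a finitely generated projective $\Lambda$-module on which a commutative $\Oc$-algebra $R'$ acts $\Lambda$-linearly. Let $\Xc$ be a set of primes of $R'$ and let $S$ be the complement of their union.

\begin{Hyp}\label{HypS}\leavevmode
\begin{enumerate}
\item Either $\Xc$ has one element, or $\Xc$ is countable and none of its elements contains $p$.
\item Each $s\in S$ acts injectively on $\Pc$, with cokernel in $\Cc$.
\end{enumerate}
\end{Hyp}

\begin{Lem}\label{LemPivot}
Let $v\in R'^{\,n}$ be non-zero modulo each $\p\in\Xc$. There is $g\in\GL_n(\Oc)$ such that the first coordinate of $gv$ lies in $S$.
\end{Lem}

\begin{proof}
If $\Xc$ has one element, permute the coordinates. Otherwise consider $v_1+tv_2+\dots+t^{n-1}v_n$ for $t\in\Oc$. As $\Oc$ injects into the domain $R'/\p$, each $\p\in\Xc$ contains this element for only finitely many $t$. The ring $\Oc$ is uncountable, so some $t$ avoids all of $\Xc$.
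\end{proof}

Let $F\in M_n(R')$ with $\det F\in S$. The adjugate matrix shows that $F$ is injective on $\Pc^n$ with cokernel in $\Cc$. Let $c(F)\in K_0(\Lambda,\Cc)$ be the class of this cokernel, which has projective dimension at most one. The evident exact sequences show that $c$ is additive on products and on the diagonal blocks of block triangular matrices. It vanishes on invertible matrices.

\begin{Lem}\label{LemDet}
We have $c(F)=c(\det F)$.
\end{Lem}

\begin{proof}
We argue by induction on $n$, the case $n\leq1$ being clear. By lemma \ref{LemPivot} applied to the first column, we may assume that the upper left entry $b$ of $F$ lies in $S$. Let $v$ be the rest of that column. Then
\[
\begin{pmatrix}1&0\\-v&b\cdot1_{n-1}\end{pmatrix}F=\begin{pmatrix}b&*\\0&F'\end{pmatrix},\qquad b\det F'=b^{n-1}\det F .
\]
So $\det F'\in S$. The induction hypothesis gives
\[
(n-1)c(b)+c(F)=c(b)+c(\det F')=(n-1)c(b)+c(\det F).\qedhere
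\]
\end{proof}

\begin{Prop}\label{PropK0}
Let $A\in M_{m\times(m+1)}(R')$, with vector of signed maximal minors $\delta$. Assume that $\delta$ is non-zero modulo each $\p\in\Xc$, and let $z\in R'^\times\delta$. Consider the complexes
\[
[\,\Pc\xrightarrow{z}\Pc^{m+1}\xrightarrow{A}\Pc^m\,],\qquad
[\,\Pc^m\xrightarrow{{}^tA}\Pc^{m+1}\xrightarrow{{}^tz}\Pc\,].
\]
In each of them the first arrow is injective, the cohomology lies in $\Cc$, and the class in $K_0(\Lambda,\Cc)$ is zero.
\end{Prop}

\begin{proof}
For $g\in\GL_{m+1}(\Oc)$, the vector of minors of $Ag^{-1}$ is $(\det g)^{-1}g\delta$. By lemma \ref{LemPivot}, we may therefore assume that $\delta_0\in S$. We may also assume that $z=\delta$. Let $F$ be the matrix of the last $m$ columns of $A$, so that $\det F=\delta_0$.

The first complex has the subcomplex $[0\to\Pc^m\xrightarrow{F}\Pc^m]$, with quotient $[\Pc\xrightarrow{\delta_0}\Pc\to0]$. So its first arrow is injective, its cohomology lies in $\Cc$, and its class is $c(F)-c(\delta_0)$.

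The second complex has the subcomplex $[0\to\Pc\xrightarrow{\delta_0}\Pc]$, with quotient $[\Pc^m\xrightarrow{{}^tF}\Pc^m\to0]$. So the same holds for it, with class $c(\delta_0)-c({}^tF)$. Both classes vanish by lemma \ref{LemDet}.
\end{proof}

\section{The Selmer group of the full modular tower}\label{SecSelmer}

Let $B=M_2(\Q)$, let $p\nmid N$, and let $\Sigma$ be the set of primes dividing $Np$. Let $U^p$ be the principal congruence subgroup of level $N$ away from $p$. We consider the tower
\[
U_0=\GL_2(\Z_p)\times U^p,\qquad U_\infty=(1+p\Z_p)\times U^p .
\]
For $n\geq1$, let $H_n\subset H$ be the image of $1+p^nM_2(\Z_p)$, and let $U_n$ be the corresponding level. The $H_n$ form the lower $p$-series of the uniform group $H_1$, which has dimension $3$.

The curve $X(Np^n)$ maps to $X_{U_n}$, and it maps to $\operatorname{Spec}\Q_{n-1}$ by the Weil pairing. The group $(1+p\Z_p)/(1+p^n\Z_p)$ of the first covering acts on $\Q_{n-1}$ through the determinant. As $p$ is odd, this identifies it with $\Gamma_{n-1}$. Hence
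\begin{equation}\label{EqFull}
X(Np^n)\simeq X_{U_n}\otimes_\Q\Q_{n-1},\qquad \GL_2(\Z_p)\simeq H\times\Gamma .
\end{equation}
Under this isomorphism, $H$ is the subgroup defined in the introduction.

Let $\Sel\subset H^1(\Ac)$ be the direct limit of the groups of classes whose localization at $p$ lies in the image of the Kummer map.

\begin{Prop}\label{PropKummer}
Every class in $H^1(\Q_p,\Ac)$ lies in the image of the Kummer map at some finite level. In particular $\Sel=H^1(\Ac)$.
\end{Prop}

\begin{proof}
Put $M_n=\Hom_\Oc(T_{U_n},\Oc)$ and $\Ac_n=T_{U_n}\otimes L/\Oc$, so that $\Ac_n^\vee=M_n$. Let $I_n\subset M_n$ be the submodule of vectors fixed by an open subgroup of the inertia group at $p$. Let $\Ac_n^0\subset\Ac_n$ be its annihilator.

The cyclotomic $\Z_p$-extension $\Q_{p,\infty}$ of $\Q_p$ is deeply ramified. By \cite[Proposition 4.3]{CG}, the image of the Kummer map in $H^1(\Q_{p,\infty},\Ac_n)$ is therefore the image of $H^1(\Q_{p,\infty},\Ac_n^0)$. By Shapiro's lemma, it is enough to show that $\varinjlim\Ac_n/\Ac_n^0=0$. Dually, we must show that the submodule $I=\varprojlim I_n$ of $M=\varprojlim M_n$ is zero.

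We first show that
\begin{equation}\label{EqOrd}
\rank_\Oc I_n=O(p^{2n}).
\end{equation}
Suppose that a newform $f$ contributes to $I_n$. Its two Hodge--Tate weights are distinct, so the vectors of its Galois representation fixed by an open subgroup of inertia form a $G_{\Q_p}$-stable line. Twist $f$ by a Dirichlet character $\psi$ of $p$-power conductor so that this line becomes unramified. By local-global compatibility at $p$ \cite{Sai}, the resulting newform $g$ is ordinary.

So $\pi(f)_p$ is a subquotient of a principal series. Both inducing characters have conductor dividing $p^n$, because $\pi(f)_p$ has a vector fixed by $1+p^nM_2(\Z_p)$. Hence the level of $g$ divides $N^2p^n$. We now count.
\begin{itemize}
\item The ordinary Hecke algebra is finite over the weight algebra \cite{Hid}, so there are $O(p^n)$ possible forms $g$.
\item The central character of $f$ is trivial on $1+p\Z_p$, so $g$ determines $\psi$ up to $p-1$ choices.
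\item The invariants of $1+p^nM_2(\Z_p)$ in $\pi(f)_p$ have dimension at most $(p+1)p^{n-1}$.
\item The invariants of $U^p$ in the component of $\pi(f)$ away from $p$ have dimension bounded in terms of $N$.
\end{itemize}
This proves \eqref{EqOrd}.

Let $Y$ be a finitely generated $\Oc[[H_1]]$-module of rank $r$. By \cite[Theorem 1.10]{Har},
\[
\rank_\Oc Y_{H_n}=r\,p^{3(n-1)}+O(p^{2n}).
\]
By the proof of proposition \ref{PropTower}, $M_{H_n}=M_n$. So $(M/I)_{H_n}$ is the quotient of $M_n$ by a submodule of $I_n$. By \eqref{EqOrd}, the modules $M$ and $M/I$ have the same rank. Hence $I$ is a torsion submodule of the projective module $M$, and $I=0$.
\end{proof}

\section{The main theorems}

\subsection{Proofs of theorem \ref{TheoMain} and corollary \ref{CorETNC}}

\begin{Lem}\label{LemCheck}
Let $R'=\Rc$, and let $\Pc$ be $P[[\Gamma]]$ or $P^*[[\Gamma]]$. In case (a), let $\Xc$ be the set of kernels of the maps $\Rc\to\Lambda_x$, for $x$ occurring in some $P_U$. In case (b), let $\Xc=\{\m\Rc\}$. Then assumption \ref{HypS} holds, and $\delta$ is non-zero modulo each $\p\in\Xc$.
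\end{Lem}

\begin{proof}
We treat $P[[\Gamma]]$. The argument for $P^*[[\Gamma]]$ is the same.

In case (a), the set $\Xc$ is countable and its elements do not contain $p$. By proposition \ref{PropTower}, $P_U[[\Gamma]]$ embeds $\Rc$-linearly in a finite direct sum of domains $\Lambda_x[1/p]$. So $s\in S$ is injective on each $P_U[[\Gamma]]$, and hence on their inverse limit $\Pc$. Its cokernel is torsion by additivity of the rank. The assertion on $\delta$ is theorem \ref{TheoKato}.

In case (b), an element $s\in S$ has a finite Weierstrass degree $d$. Weierstrass division gives an exact sequence
\[
0\longrightarrow\Rc\xrightarrow{\ s\ }\Rc\longrightarrow R^d\longrightarrow0,
\]
which is split as a sequence of topological $R$-modules. Apply $P\hat\otimes_R-$. We find that $s$ is injective on $\Pc$ with cokernel $P^d$, which is finitely generated over $\Oc[[H]]$. The assertion on $\delta$ was seen in the proof of proposition \ref{PropUniv}.
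\end{proof}

\begin{proof}[Proof of theorem \ref{TheoMain}]
Let $\z$ and $Z$ be the zeta morphisms attached to the descriptions \eqref{EqTypic} of $\Tc$ and $\Ac$. By theorem \ref{TheoNak} and the naturality in lemma \ref{LemMatrix}, $\z$ induces $\z_x$ on each newform of the tower. This determines $\z$, because $H^1(\Tc)$ is the inverse limit of the modules $H^1(T_{U,\Iw})\subset P_U[[\Gamma]]^{m+1}$, which have no $p$-torsion.

By proposition \ref{PropUniv}, $z$ is a unit multiple of $\delta$. By lemma \ref{LemCheck}, proposition \ref{PropK0} applies to $P[[\Gamma]]$ and to $P^*[[\Gamma]]$. By \eqref{EqCone}, the cone of $\z$ is the first complex of that proposition for $\Pc=P[[\Gamma]]$. This gives the injectivity of $\z$ and the second assertion.

The cohomology groups of $C(D)$ are $\ker Z$, $\coker Z$ and $H^2(\Ac)$. The dual of $C(D)$ is the second complex of proposition \ref{PropK0} for $\Pc=P^*[[\Gamma]]$. Its first arrow is injective, so $H^2(\Ac)=0$. Its two remaining cohomology groups lie in $\Cc$. Its class is zero, so they have the same class in $K_0(\Cc)$.
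\end{proof}

\paragraph{Remark:}
If $\Tc\neq0$, condition \eqref{mu} is necessary for the conclusion in case (b). Indeed, $H^2$ is right exact. If $H^2(\Tc)$ is finitely generated over $\Oc[[H]]$, then $H^2(T_{U,\Iw})$ is finitely generated over $\Oc$ for small $U$. Its quotient $H^2(\rb_\Iw)$ is then finite.

\begin{proof}[Proof of corollary \ref{CorETNC}]
Let $\iota_\chi:R\to R$ classify $T\otimes\chi$, and replace $A,\delta,z$ by their images under $\iota_\chi$. The cone to be studied is then $C(P_U)$. It is perfect by proposition \ref{PropTower}.

Take $\Lambda=\Oc[\Delta]$, $R'=R$ and $\Pc=P_U$. Let $\Cc$ be the category of modules of finite cardinality, so that $K_0(\Lambda,\Cc)=K_0(\Oc[\Delta],L)$. Let $\Xc$ be the finite set of kernels of the classical points occurring in $P_U$. Each $s\in S$ is invertible on $P_U[1/p]$, so assumption \ref{HypS} holds.

The Euler factors at $\Sigma$ do not vanish at the central point. By the hypothesis on $L$-values and the explicit reciprocity law, $z$ is therefore non-zero modulo each $\p\in\Xc$. So is $\delta$, by proposition \ref{PropUniv}. We conclude by proposition \ref{PropK0}.
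\end{proof}

\subsection{Proof of theorem \ref{TheoE}}

Take $\Oc=\Z_p$ and $\rb=E[p]$. We check the hypotheses of case (b) of theorem \ref{TheoMain} for $p$ larger than a constant depending only on $E$.

The representation $\rb$ is surjective by Serre's open image theorem. As $E$ is ordinary at $p$, the ratio of the two characters in $\rb|G_{\Q_p}$ is $\bar\chi_{\mathrm{cyc}}\lambda^{-2}$, where $\lambda$ is unramified and sends Frobenius to $a_p(E)$. On inertia, this ratio differs from $1$ and from $\bar\chi_{\mathrm{cyc}}^{-1}$. It equals $\bar\chi_{\mathrm{cyc}}$ only if $a_p(E)\equiv\pm1\bmod p$. For $p\geq7$, the Hasse bound and our hypothesis exclude this.

For a good ordinary prime $p>3$ at which the action on $T_pE$ is surjective, Mazur's Main Conjecture is \cite[Theorem 1.1.2(b)]{BCS}. By \cite[\S17.13]{Kato}, it is equivalent to Kato's Main Conjecture at the point $T_pE$. So assumption \ref{HypMain} holds.

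By \cite[Theorem 1.3]{GZ}, the dual fine Selmer group of $E$ over $\Q_\infty$ is finitely generated over $\Z_p$ for all large $p$. By Poitou--Tate duality, this group is the kernel of
\[
H^2((T_pE)_\Iw)\longrightarrow\bigoplus_{\ell\in\Sigma}H^2(\Q_\ell,(T_pE)_\Iw).
\]
The target is finitely generated over $\Z_p$, because every prime is finitely decomposed in $\Q_\infty$. Hence $H^2(\rb_\Iw)=H^2((T_pE)_\Iw)/p$ is finite for every $\Sigma$. This is \eqref{mu}.

Apply the third assertion of theorem \ref{TheoMain} to the tower of section \ref{SecSelmer}. By \eqref{EqFull}, its group is $\GL_2(\Z_p)$ and its module $\Ac$ is that of the introduction. By proposition \ref{PropKummer}, $H^1(\Ac)=\Sel$. This proves theorem \ref{TheoE}.\qed

\begin{thebibliography}{CFKSV}
\bibitem[BCS]{BCS} A.~Burungale, F.~Castella, C.~Skinner, \emph{Base change and Iwasawa Main Conjectures for $\GL_2$}, arXiv:2405.00270.
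\bibitem[BF]{BF} D.~Burns, M.~Flach, \emph{Tamagawa numbers for motives with (non-commutative) coefficients}, Doc. Math. 6 (2001).
\bibitem[Car]{Car} H.~Carayol, \emph{Formes modulaires et repr\'esentations galoisiennes \`a valeurs dans un anneau local complet}, Contemp. Math. 165 (1994).
\bibitem[CFKSV]{CFKSV} J.~Coates, T.~Fukaya, K.~Kato, R.~Sujatha, O.~Venjakob, \emph{The $\GL_2$ main conjecture for elliptic curves without complex multiplication}, Publ. Math. IH\'ES 101 (2005).
\bibitem[CG]{CG} J.~Coates, R.~Greenberg, \emph{Kummer theory for abelian varieties over local fields}, Invent. Math. 124 (1996).
\bibitem[CS]{CS} J.~Coates, R.~Sujatha, \emph{Fine Selmer groups of elliptic curves over $p$-adic Lie extensions}, Math. Ann. 331 (2005).
\bibitem[CW]{CW} P.~Colmez, S.~Wang, \emph{Une factorisation de la cohomologie compl\'et\'ee et du syst\`eme de Beilinson--Kato}, arXiv:2104.09200.
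\bibitem[EPW]{EPW} M.~Emerton, R.~Pollack, T.~Weston, \emph{Variation of Iwasawa invariants in Hida families}, Invent. Math. 163 (2006).
\bibitem[FK]{FK} T.~Fukaya, K.~Kato, \emph{A formulation of conjectures on $p$-adic zeta functions in non-commutative Iwasawa theory}, Amer. Math. Soc. Transl. Ser. 2, 219 (2006).
\bibitem[Fou]{Fou} O.~Fouquet, \emph{The Equivariant Tamagawa Number Conjectures for modular motives with coefficients in Hecke algebras}, arXiv:2501.07105.
\bibitem[FW]{FW} O.~Fouquet, X.~Wan, \emph{The Iwasawa Main Conjecture for universal families of modular motives}, arXiv:2107.13726.
\bibitem[GZ]{GZ} H.~Geng, S.~Zhai, \emph{On Greenberg's conjecture for elliptic curves}, arXiv:2612.29268.
\bibitem[Har]{Har} M.~Harris, \emph{$p$-adic representations arising from descent on abelian varieties}, Compositio Math. 39 (1979); correction, ibid. 121 (2000).
\bibitem[Hid]{Hid} H.~Hida, \emph{Galois representations into $\GL_2(\Z_p[[X]])$ attached to ordinary cusp forms}, Invent. Math. 85 (1986).
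\bibitem[HY]{HY} W.~He, X.~Yan, \emph{Cusp distribution and $\ell$-divisibility of cyclotomic $L$-values}, arXiv:2612.21606.
\bibitem[Kak]{Kak} M.~Kakde, \emph{The main conjecture of Iwasawa theory for totally real fields}, Invent. Math. 193 (2013).
\bibitem[Kat]{Kato} K.~Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque 295 (2004).
\bibitem[Nak]{Nak} K.~Nakamura, \emph{Zeta morphisms for rank two universal deformations}, Invent. Math. 234 (2023).
\bibitem[RW]{RW} J.~Ritter, A.~Weiss, \emph{On the ``main conjecture'' of equivariant Iwasawa theory}, J. Amer. Math. Soc. 24 (2011).
\bibitem[Sai]{Sai} T.~Saito, \emph{Modular forms and $p$-adic Hodge theory}, Invent. Math. 129 (1997).
\end{thebibliography}
\end{document}
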